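# Directed Feedback Vertex Set in Single-Exponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that, given a digraph with $n$ vertices and $m$ arcs, finds at most $k$ vertices meeting all directed cycles, or reports that no such set exists, in time $2^{O(k)}(n+m)$. The same bound holds for Directed Feedback Arc Set. All previous fixed-parameter algorithms for general digraphs have a factor $k!$ in their running time, and even time $2^{o(k\log k)}n^{O(1)}$ was open.

## 1. Introduction

A *feedback vertex set* of a digraph is a set of vertices that meets every directed cycle. A *feedback arc set* is a set of arcs with the same property. Directed Feedback Vertex Set (DFVS) and Directed Feedback Arc Set (DFAS) ask for such a set of size at most $k$. Both are among Karp's original NP-complete problems [5].

### Previous results

| Source | Running time on general digraphs |
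|---|---|
| Chen, Liu, Lu, O'Sullivan and Razgon, 2008 [2] | $4^k\,k!\;n^{O(1)}$ |
| Lokshtanov, Ramanujan and Saurabh, 2018 [7] | $O(4^k\,k!\,k^5(n+m))$ |
| Xiong and Xiao, 2024 [11] | $k!\,2^{o(k)}(n+m)$ |
| **This paper** | $2^{O(k)}(n+m)$ |

Whether time $c^kn^{O(1)}$ is possible is posed as an open problem in [7, 8, 11]. In September 2026, Lokshtanov, Saurabh and Xue [8] achieved it for planar digraphs. They describe even a $2^{o(k\log k)}n^{O(1)}$ algorithm for general digraphs as a major open problem. On the negative side, DFVS has no polynomial kernel unless $\mathrm{NP}\subseteq\mathrm{coNP/poly}$ [6].

### New results

**Theorem 1.** *DFVS and DFAS can be solved deterministically in time $2^{O(k)}(n+m)$.*

Theorem 1 follows by known reductions from the next theorem.

**Theorem 2.** *Given a digraph $G$, a feedback vertex set $T$ of $G$ and an integer $k$, one can find a feedback arc set of size at most $k$, or decide that none exists, deterministically in time $2^{O(k+|T|)}(n+m)$ and polynomial space.*

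The proof of Theorem 2 uses only standard facts about flows and cuts. The constant in the exponent is large, and we do not optimize it.

### Approach and credit

The factor $k!$ in earlier algorithms comes from guessing how the vertices of $T$ are ordered in a topological order of the solution.

Chini and Saivasan [3] removed a factorial of the same kind from consistency checking for memory models. There the task is to order $k$ write events so that certain graphs become acyclic. Their *snapshot orders* build the order from its end and remember only the set of elements already placed. This replaces the search over orders by a search through a lattice of sets.

We borrow the term *snapshot* for a similar notion in DFVS. For a suitably chosen optimum, the arcs deleted so far depend only on the current snapshot, and not on the order in which it was built (Lemma 5). We cannot fill a table as in [3], because the snapshots depend on the unknown optimum. But we may move through them along any chain we like. We prove that some chain has a description of $O(k+|T|)$ bits, and the algorithm tries all descriptions.

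The description is recursive. Suppose a subproblem contains $\mu$ unknown objects. We can afford $O(\sqrt{\min(a,\mu-a)})$ bits to name a vertex that splits it into parts of sizes $a$ and $\mu-a$, because such costs sum to $O(\mu)$.

To look for a splitting vertex, we spend $O(\log^2 2q)$ bits to enclose each of $q$ unknown objects in a known set with fewer than $2q$ exits, for some $q$. If no exit gives a good split, we move to a subproblem in which every remaining exit leads to very few objects, and we record the sets. Each object pays for this at most once per value of $q$. If we later meet many of the same objects, the recorded sets let us name many small subproblems cheaply, or determine many objects outright.

Section 3 adapts the important-separator branching and pushing arguments of [1, 2, 9]; see also [4, Chapter 8]. The new arguments are in Sections 4 and 5.

## 2. Snapshots

Digraphs may have loops and parallel arcs. For a vertex set $Z$, let $\delta(Z)$ be the set of arcs leaving $Z$, and let $d(Z)=|\delta(Z)|$. The function $d$ is submodular. Logarithms are to base 2.

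Our procedures read bits from an *advice string* and are otherwise deterministic, with ties broken by a fixed rule. A procedure aborts if an instruction cannot be carried out or the advice runs out.

Fix $G$, $T$ and $k$, and call the vertices of $T$ *terminals*. Until Section 6, assume that $G$ has a feedback arc set of size at most $k$.

**The target solution.** Number the vertices of $G-T$ by $1,2,\dots$ in a topological order, and give every terminal the number $0$. The *weight* of an arc is the number of its tail. Let $X$ be a feedback arc set of minimum size and, subject to that, of maximum total weight.

For $z\in V(G)$, let $R(z)$ be the set of vertices reachable from $z$ in $G-X$, including $z$. A *snapshot* is a set $S\subseteq V(G)$ such that $R(z)\subseteq S$ for all $z\in S$. Equivalently, it is a final segment of some topological order of $G-X$.

**Keys.** Let $H$ be $G$ together with a new vertex $\omega$ and an arc $t\omega$ for each terminal $t$. The *keys* are the arcs of $X$ and the arcs $t\omega$. There are at most $N:=k+|T|$ keys. For a snapshot $S$, let $H_S$ be $H$ without the keys whose tails lie in $S$.

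The algorithm maintains a *current graph*, initially $H$, and deletes arcs from it. A terminal $t$ is *active* if the arc $t\omega$ is still present. On the advice that we construct, the current graph is always $H_S$ for some snapshot $S$, and we then say that we are *at $S$*. At $S$, define

$$K(z)=\{\text{keys with tail in }R(z)\setminus S\},\qquad \mu(z)=|K(z)|.$$

To *clear* $z$ means to delete exactly $K(z)$. This moves us from $S$ to the snapshot $S\cup R(z)$. The sets $R(z)$ never change, and the sets $K(z)$ only shrink.

The algorithm does not know $X$, $S$, $R$, $K$ or $\mu$. They are used only to choose the advice.

**Lemma 3.** *At any snapshot $S$:*

- *(a) No arc of $H_S$ leaves $S$, and every cycle of $H_S$ contains an active terminal.*
- *(b) If $u\in R(z)$, then $K(u)\subseteq K(z)$ and $R(u)\setminus\{u\}\subseteq R(z)\setminus\{z\}$.*
- *(c) Every path in $H_S$ from a vertex of $R(z)$ to $\omega$ contains a key, and its first key lies in $K(z)$.*
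- *(d) $\mu(z)>0$ if and only if $z$ can reach $\omega$ in $H_S$.*
- *(e) The tail of every key lies in $R(t)$ for some terminal $t$.*

*Proof.* (a) An arc of $H_S$ with tail in $S$ is an arc of $G-X$, so its head is in $S$. A cycle of $H_S$ contains an arc of $X$, whose tail is outside $S$. Hence the cycle avoids $S$. It contains a terminal, which is therefore active.

(b) Reachability is transitive and $G-X$ is acyclic.

(c) The last arc of the path is a key, and all arcs before the first key belong to $G-X$.

For (d) and (e), note that by minimality each $x\in X$ lies on a cycle $C_x$ that contains no other arc of $X$. This cycle contains a terminal, which gives (e).

The "if" part of (d) follows from (c). Conversely, if $t\omega\in K(z)$, then $z$ reaches $\omega$. If $x\in X\cap K(z)$, then $C_x$ lies in $H_S$ and is reachable from $z$. It contains an active terminal by (a), so again $z$ reaches $\omega$. ∎

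## 3. Clearing a vertex that reaches no other active terminal

The following procedure is the usual branching for important cuts, written in terms of advice. Its input is a digraph $D$ containing $\omega$ and a vertex $z\ne\omega$.

> **Cut$(D,z)$.** Set $Z=\{z\}$ and $E'=\emptyset$. Repeat the following steps, computing cuts in $D-E'$.
>
> 1. Let $\rho=\min\{d(Z'):Z\subseteq Z',\ \omega\notin Z'\}$. Replace $Z$ by the unique maximal set attaining this minimum.
> 2. If $\rho=0$, return $Z$.
> 3. Take an arc $e$ leaving $Z$ and read a bit. On 0, add $e$ to $E'$. On 1, add the head of $e$ to $Z$.

**Lemma 4.** *Suppose that $z\in R$, $\omega\notin R$, and every vertex of $R$ is reachable from $z$ in $D[R]$. Let $p=d_D(R)$. On some advice of at most $2p$ bits, Cut returns a set $Z\supseteq R$ with $\omega\notin Z$ and $d_D(Z)\le p$.*

*Proof.* We maintain a set $Q\supseteq R\cup Z$ with $\omega\notin Q$ and
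$$d_{D-E'}(Q)+|E'|\le p.$$
Initially $Q=R$.

When step 1 computes the new set $Z$, the set $Q\cap Z$ contains the old one. Hence $d(Q\cap Z)\ge d(Z)$. Submodularity gives $d(Q\cup Z)\le d(Q)$, so we may replace $Q$ by $Q\cup Z$. In step 3, the advice is 1 exactly when the head of $e$ lies in $Q$. Both answers preserve the invariant.

An answer 0 increases $|E'|$ by one and decreases $\rho$ by at most one. An answer 1 increases $\rho$, by the maximality of $Z$. So each bit increases $\rho+2|E'|$ by at least one. By the invariant this quantity is at most $2p$, so at most $2p$ bits are read.

At the end $\delta_D(Z)\subseteq E'$, which gives $d_D(Z)\le p$. No arc of $E'$ has its head in $R$. Thus all of $R$ is reachable from $z$ in $D-E'$, and $R\subseteq Z$. ∎

> **Peel$(z)$.** Form $D$ from the current graph by removing the arcs $t\omega$ and then redirecting to $\omega$ every arc that enters an active terminal. The arcs of $D$ keep their identities as arcs of $G$. Let $Z=\mathrm{Cut}(D,z)$. Delete from the current graph the arcs of $\delta_D(Z)$, and the arc $z\omega$ if it is present.

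**Lemma 5.** *Suppose we are at $S$ and $R(z)\setminus\{z\}$ contains no active terminal. On some advice of at most $2\mu(z)$ bits, Peel$(z)$ clears $z$.*

*Proof.* Let $Y=X\cap K(z)$. The set $K(z)$ consists of $Y$ and, if present, $z\omega$. So it suffices to make Cut return a set $Z$ with $\delta_D(Z)=Y$.

An *escape* is a walk in $D$ that starts with an arc of $Y$ and ends at $\omega$. We need two facts.

*(i) If an arc set $Y'$ meets every escape, then $(X\setminus Y)\cup Y'$ is a feedback arc set of $G$.*

A cycle of $G$ that avoids $X\setminus Y$ lies in $H_S$ and contains an arc of $Y$. By Lemma 3(a), it also contains an active terminal. Following the cycle from that arc until it first enters an active terminal gives an escape. Hence the cycle meets $Y'$.

*(ii) Arc weights strictly increase along every escape.*

In $D$, no arc enters an active terminal and no arc leaves $S$. So the internal vertices of an escape are not terminals. The claim follows from the numbering of the vertices.

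By (i) and the minimality of $X$, every arc set that meets all escapes has at least $|Y|$ arcs. Menger's theorem, applied in the line digraph of $D$, gives $|Y|$ arc-disjoint escapes. Each arc of $Y$ is the first arc of exactly one of them.

No arc of $G-X$ with tail in $R(z)$ is redirected. Indeed, its head lies in $R(z)$ and differs from $z$, since $G-X$ is acyclic. Hence all of $R(z)$ is reachable from $z$ in $D[R(z)]$, and $\delta_D(R(z))\subseteq Y$.

By Lemma 4, at most $2|Y|$ bits make Cut return a set $Z\supseteq R(z)$ such that $Y'=\delta_D(Z)$ has at most $|Y|$ arcs. Every escape starts in $Z$ and ends outside $Z$. Therefore $Y'$ consists of exactly one arc from each of the $|Y|$ disjoint escapes.

By (i), $X'=(X\setminus Y)\cup Y'$ is a feedback arc set. By the minimality of $X$, this union is disjoint and $|X'|=|X|$. If $Y'\ne Y$, then (ii) shows that $X'$ has larger weight than $X$, a contradiction. ∎

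## 4. Three tools

### 4.1 Enclosing many keys with few bits

For $A\subseteq V(G)$, define its *rank* in the current graph by
$$r(A)=\min\{d(F):A\subseteq F\subseteq V(G)\}.$$
This equals the maximum number of arc-disjoint paths from $A$ to $\omega$, and it is monotone in $A$. A *prefix* of a path ending at $\omega$ is an initial segment of its vertex sequence that excludes $\omega$. A prefix may be empty.

> **Probe$(z)$.** Set $q=1$ and take a path $P_1$ from $z$ to $\omega$. Repeatedly read a bit.
>
> - On 1, read an index $i\le q$. Let $A$ be the shortest prefix of $P_i$ with $r(A)\ge2q$. Replace the list of paths by $2q$ arc-disjoint paths from $A$ to $\omega$, and double $q$.
> - On 0, stop. For each $i\le q$, let $B_i$ be the longest prefix of $P_i$ with $r(B_i)<2q$. Compute a set $F_i$ with $B_i\subseteq F_i\subseteq V(G)$ and $d(F_i)<2q$. Return $q$, the paths $P_i$ and the sets $F_i$.

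**Lemma 6.** *Suppose we are at a snapshot and $\mu(z)>0$. There is advice on which Probe$(z)$ returns a power of two $q\le\mu(z)$, reads $O(\log^2 2q)$ bits, and has the following properties.*

- *Every $P_i$ starts in $R(z)$.*
- *The first keys $x_1,\dots,x_q$ of $P_1,\dots,P_q$ are distinct elements of $K(z)$.*
- *The tail of $x_i$ lies in $F_i$ for every $i$.*

*Proof.* The initial path exists by Lemma 3(d). We maintain the property that all paths start in $R(z)$. Their first keys $x_i$ then lie in $K(z)$ by Lemma 3(c). They are distinct because the paths are arc-disjoint. In particular, $q\le\mu(z)$ throughout.

Let $L_i$ be the prefix of $P_i$ that ends at the tail of $x_i$. Then $L_i\subseteq R(z)$. If $r(L_i)\ge2q$ for some $i$, advise 1 and this $i$. Then $A\subseteq L_i$, so the new paths also start in $R(z)$. Otherwise advise 0. In that case $L_i\subseteq B_i\subseteq F_i$ for all $i$.

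For the final value of $q$, there are $\log 2q$ rounds, each reading $O(\log 2q)$ bits. ∎

The advice does not say where the individual keys lie on their paths. The sets $F_i$ may extend past them.

### 4.2 Portals and marks

The *portals* of a set $F\subseteq V(G)$ in the current graph are:

- the heads, other than $\omega$, of the arcs leaving $F$;
- the active terminals in $F$.

There are at most $d(F)$ portals. Deleting arcs creates no new portals.

For a power of two $q$, put
$$\lambda_q=\max\{1,\lfloor q^{1/3}/4\rfloor\}.$$
We will use the bounds
$$q^{1/3}/8\le\lambda_q\le q,\qquad \lambda_q-1\le q/4,\qquad \lambda_q\ge2\ \Longrightarrow\ q\ge64\lambda_q^3. \tag{1}$$

A *mark* is a pair $(q,F)$, where $q$ is a power of two, $F\subseteq V(G)$ and $d(F)<2q$. Given a family $\mathcal M$ of marks, we call $F$ a *$q$-marked set* if $(q,F)\in\mathcal M$.

The family $\mathcal M$ is *valid for $z$* if, for every $(q,F)\in\mathcal M$, every portal $p$ of $F$ that lies in $R(z)\setminus\{z\}$ satisfies $\mu(p)<\lambda_q$.

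**Lemma 7.**

- *(a) If $\mathcal M$ is valid for $z$ at $S$, then it is valid for every $u\in R(z)$ at every snapshot containing $S$.*
- *(b) Let $u\in F$, and let $\Pi$ be the set of portals of $F$ in $R(u)\setminus\{u\}$. After all vertices of $\Pi$ are cleared, $R(u)\setminus\{u\}$ contains no active terminal.*

*Proof.* (a) Portal sets and the values of $\mu$ only shrink as the snapshot grows. Now apply Lemma 3(b).

(b) Let $t\in R(u)\setminus\{u\}$ be active before the clearing. If $t\in F$, then $t\in\Pi$. Otherwise, a path from $u$ to $t$ in $G-X$ leaves $F$. Its first vertex $p$ outside $F$ belongs to $\Pi$, and $t\in R(p)$. In both cases, clearing $\Pi$ deletes $t\omega$. ∎

### 4.3 Selecting a batch of small sets

**Lemma 8.** *Let $J_1,\dots,J_\ell$ be sets, each with fewer than $\lambda$ elements, whose union has at least $q/4>0$ elements. Then there are an integer $s$ with $1\le s<\lambda$ and indices $i_1<\dots<i_b$ such that $b\ge q/(16s^2)$ and*
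$$|J_{i_a}\setminus(J_{i_1}\cup\dots\cup J_{i_{a-1}})|\ge s\qquad\text{for }a=1,\dots,b.$$

*Proof.* Let $s$ run through the powers of two below $\lambda$ in decreasing order, ending with $s=1$. For each $s$, scan the sets in index order. Select a set if it has at least $s$ elements not covered by the sets selected so far, in this scan or earlier ones.

A set selected in scan $s$ covers fewer than $2s$ new elements. In the first scan this holds because $\lambda\le2s$. In a later scan it holds because the set would otherwise have been selected in the previous scan.

After the last scan the whole union is covered. So if $b_s$ sets are selected in scan $s$, then $\sum_s2s\,b_s\ge q/4$. If $b_s<q/(16s^2)$ held for all $s$, this sum would be less than $(q/8)\sum_s1/s\le q/4$. Hence some scan has $b_s\ge q/(16s^2)$. Take the sets selected in that scan. ∎

## 5. Clearing an arbitrary vertex

To *read a sublist* of a known list of length at most $2q$, we read its length $b$ and then its index among all $b$-element sets of positions. This takes at most $O(\log2q)+\log\binom{2q}{b}$ bits.

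> **Clear$(z,\mathcal M)$.**
>
> 1. If $z$ cannot reach $\omega$ in the current graph, return.
> 2. Run Probe$(z)$ to obtain $q$, $P_1,\dots,P_q$ and $F_1,\dots,F_q$. Then compute the following.
>    - For each $i$, let $u_i$ be the first vertex of $P_i$ that lies in a $q$-marked set of $\mathcal M$. Let $\Lambda_i$ list the portals of one such set containing $u_i$. If $P_i$ meets no $q$-marked set, put $u_i=z$ and let $\Lambda_i$ be empty.
>    - Put $\Lambda_0=(u_1,\dots,u_q)$.
>    - The *candidates* are $z$, the vertices $u_1,\dots,u_q$, and all portals of $F_1,\dots,F_q$.
> 3. Read two bits and perform the corresponding move.
>    - **Split.** Read a candidate $u$. Call Clear$(u,\mathcal M)$.
>    - **Mark.** Read a candidate $u$. Call Clear$(u,\mathcal M\cup\{(q,F_1),\dots,(q,F_q)\})$.
>    - **Batch.** Read $i\in\{0,\dots,q\}$ and a sublist of $\Lambda_i$. Call Clear$(p,\mathcal M)$ for each entry $p$ of the sublist, in order.
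>    - **Finish.** Proceed as in Batch, with $i\ge1$. Then call Peel$(u_i)$.
> 4. Call Clear$(z,\mathcal M)$.

Marks are passed by value. In particular, step 4 does not use the marks added in step 3.

### The potential

Let $g(a)=2a-\sqrt a$. On the nonnegative integers, $g$ is superadditive and satisfies $a\le g(a)\le2a$.

For a key $x$, let $\beta_{\mathcal M}(x)$ be the sum of $q^{-1/2}$ over those $q\in\{1,2,4,\dots\}$ for which the tail of $x$ lies in no $q$-marked set of $\mathcal M$. Then $0\le\beta_{\mathcal M}(x)<4$, and adding marks cannot increase $\beta_{\mathcal M}(x)$.

The *potential* of a call Clear$(z,\mathcal M)$, evaluated when the call starts, is
$$\Psi=g(\mu(z))+\sum_{x\in K(z)}\beta_{\mathcal M}(x).$$
It satisfies $0\le\Psi\le6\mu(z)$.

**Proposition 9.** *There is an absolute constant $C$ with the following property. If we are at a snapshot and $\mathcal M$ is valid for $z$, then on some advice of at most $C\Psi$ bits, Clear$(z,\mathcal M)$ terminates and clears $z$.*

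*Proof.* If $\mu(z)=0$, the call returns in step 1 by Lemma 3(d) and reads nothing. So assume $\mu_0:=\mu(z)>0$.

**Plan of the induction.** We will choose a move in which every recursive call is made on a vertex of $R(z)$, with a family of marks that contains $\mathcal M$ and is valid for that vertex. If Peel is used, it will be applied to a vertex of $R(z)$ that satisfies the hypothesis of Lemma 5.

Suppose each of these operations clears its vertex. Then the snapshot at the start of each operation is determined. Since step 4 clears $z$, the key sets deleted by the operations partition $K(z)$.

Define the *gain* $\gamma$ of the move as $\Psi$ minus the sum of the potentials of the recursive calls in steps 3 and 4. If these calls have $a_1,\dots,a_h$ keys to delete, then
$$\gamma\ \ge\ g(\mu_0)-\sum_{j=1}^h g(a_j)\ \ge\ 0. \tag{2}$$
Any decrease of the $\beta$-terms caused by new marks adds to this lower bound.

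We will show that $\gamma\ge1/4$ and that $O(\gamma)$ bits are read outside the recursive calls, with an absolute implied constant. Take $C$ to be that constant. Every recursive call then has potential at most $\Psi-1/4$. By induction on $\lfloor4\Psi\rfloor$, each of them clears its vertex on suitable advice, and the total advice has length at most $C\gamma+C(\Psi-\gamma)=C\Psi$.

**Common setup.** Run Probe with the advice from Lemma 6, and let $x_1,\dots,x_q$ be the keys given there. Write $\lambda=\lambda_q$. From now on, $K$ and $\mu$ refer to the snapshot at the start of the call.

There are $O(q^2)$ candidates. So Probe, the choice of move, and the choice of a candidate or an index together take
$$O(\log^2 2q)=O(\sqrt\lambda)$$
bits, by (1). Call these bits the *overhead*. In every case we will prove $\gamma\ge\sqrt\lambda/4$. This gives $\gamma\ge1/4$ and shows that the overhead is $O(\gamma)$.

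Call a vertex $u\in R(z)$ *light* if $\mu(u)<\lambda$, and *heavy* if $\mu(u)>\mu_0-\lambda$. The vertex $z$ is heavy.

Call an index $i$ *old* if the tail of $x_i$ lies in a $q$-marked set of $\mathcal M$, and *new* otherwise. If $i$ is old, then $u_i$ occurs on $P_i$ no later than the tail of its first key $x_i$. Hence
$$u_i\in R(z)\quad\text{and}\quad x_i\in K(u_i)\qquad\text{for every old }i. \tag{3}$$

We use the first of the following cases that applies.

**Case 1: some candidate $u\in R(z)$ is neither light nor heavy.**

Use Split with $u$. The two recursive calls have $\mu(u)$ and $\mu_0-\mu(u)$ keys. Denote these two numbers by $a\le a'$; both are at least $\lambda$. Since $\sqrt{a+a'}-\sqrt{a'}\le a/(2\sqrt{a'})\le\sqrt a/2$, inequality (2) gives
$$\gamma\ge\sqrt a+\sqrt{a'}-\sqrt{a+a'}\ge\sqrt\lambda/2.$$
Only the overhead is read.

In all remaining cases, every candidate in $R(z)$ is light or heavy.

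**Case 2: at least $q/2$ indices are new.**

Among the heavy candidates in $R(z)$, let $u$ be the last in a topological order of $G-X$. It exists because $z$ is a heavy candidate. Use Mark with $u$.

Every portal of any $F_i$ that lies in $R(u)\setminus\{u\}$ is a candidate in $R(z)$. It is not heavy, by the choice of $u$, so it is light. Together with Lemma 7(a), this shows that the enlarged family is valid for $u$.

Since $u$ is heavy, at most $\lambda-1\le q/4$ keys of $K(z)$ lie outside $K(u)$. So at least $q/4$ of the keys $x_i$ with $i$ new lie in $K(u)$. The tail of each lies in the newly marked set $F_i$, so its $\beta$-term drops by $q^{-1/2}$. Therefore
$$\gamma\ge\sqrt q/4\ge\sqrt\lambda/4.$$
Only the overhead is read.

**Case 3: for some $i\in\{0,\dots,q\}$, the union of the sets $K(p)$ over the light entries $p\in R(z)$ of $\Lambda_i$ has at least $q/4$ elements.**

Some light vertex has a key, so $\lambda\ge2$. Apply Lemma 8 to the entries of $\Lambda_i$, using the set $K(p)$ for each light entry $p\in R(z)$ and the empty set for every other entry. We obtain $s<\lambda$ and a sublist of length $b$. By (1),
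$$b\ge\frac{q}{16s^2}\ge\frac{q}{16\lambda^2}\ge4\lambda.$$

Use Batch with this sublist. Its $b$ calls have $a_1,\dots,a_b$ keys, where $s\le a_j<\lambda$. The call in step 4 has $a_0=\mu_0-(a_1+\dots+a_b)$ keys. We have $\sqrt{\mu_0}-\sqrt{a_0}\le\sqrt{b\lambda}\le b/2$, so (2) gives
$$\gamma\ge\sum_{j=1}^b\sqrt{a_j}+\sqrt{a_0}-\sqrt{\mu_0}\ge b\sqrt s-\frac b2\ge\frac{b\sqrt s}{2}\ge2\lambda.$$

Reading the sublist takes $O(\log2q)$ bits plus at most
$$\log\binom{2q}{b}\le b\log\frac{2eq}{b}\le b\log(32e\,s^2)=O(b\sqrt s)$$
bits. The total is $O(\gamma)$.

**Case 4: none of the above.**

More than $q/2$ indices are old. If $u_i$ were light for every old $i$, then by (3) Case 3 would apply to $\Lambda_0$. So there is an old index $i$ for which $u:=u_i$ is heavy.

The list $\Lambda_i$ consists of the portals of a set $F$ with $u\in F$ and $(q,F)\in\mathcal M$. Let $\Pi$ be the sublist of those portals that lie in $R(u)\setminus\{u\}$. The family $\mathcal M$ is valid for $u$ by Lemma 7(a), so all vertices of $\Pi$ are light. Since Case 3 does not apply, the set
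$$J=\bigcup_{p\in\Pi}K(p)\subseteq K(u)$$
has fewer than $q/4$ elements.

Use Finish with $i$ and $\Pi$. After $\Pi$ is cleared, Lemma 7(b) shows that Lemma 5 applies to $u$. Thus Peel$(u)$ deletes the remaining $c=\mu(u)-|J|$ keys of $K(u)$ and reads at most $2c$ bits. Using $\mu_0\ge q$ and (1),
$$c\ge\mu_0-(\lambda-1)-q/4\ge q/2.$$

These $c$ keys belong to no recursive call. By (2) and the superadditivity of $g$,
$$\gamma\ge g(c)\ge c\ge q/2\ge\sqrt\lambda/4.$$
The sublist and Peel take $O(q)+2c=O(\gamma)$ bits.

In all four cases, the recursive calls that use the unchanged family $\mathcal M$ have valid marks by Lemma 7(a). This completes the induction. ∎

## 6. Proofs of the theorems

### Proof of Theorem 2

Take $C$ to be an integer. For every advice string of length $6CN$, start from $H$ and call Clear$(t,\emptyset)$ for each $t\in T$ in turn. Abort the run if $q$ in Probe or $\rho$ in Cut exceeds $N$. If a run finishes and the deleted arcs of $G$ form a feedback arc set of size at most $k$, output them. If no run does, answer that no solution exists.

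**Correctness.** Every output is checked, so the algorithm is correct when no solution exists.

Suppose a solution exists. The empty family of marks is valid for every vertex, so Proposition 9 supplies advice for each top-level call. These calls delete disjoint sets of keys, so their potentials sum to at most $6N$. The concatenated advice therefore has length at most $6CN$, and we pad it arbitrarily.

On this advice, $q\le N$ by Lemma 6, and $\rho\le N$ by the proofs of Lemmas 4 and 5. By Lemma 3(e), the run deletes all keys. So the deleted arcs of $G$ are exactly $X$.

**Running time.** Fix any advice string. Each call of Clear that passes step 1 reads at least one bit and makes $O(N)$ recursive calls. So a run makes $N^{O(1)}$ calls and creates $N^{O(1)}$ marks. Each flow computation can be stopped after $O(N)$ augmentations and so takes time $O(N(n+m))$.

The prefixes in Probe can be found within the same time per path. Start with the zero flow. Repeatedly take the first vertex of $P_i-\omega$ that can reach $\omega$ in the residual graph, and augment by one unit from it. A vertex that cannot reach $\omega$ in the residual graph never regains this ability, so the chosen vertices never move backwards along $P_i$. By max-flow min-cut, the $j$-th chosen vertex ends the shortest prefix of rank at least $j$. Stop after $2q$ augmentations, or when none is possible.

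All other operations take time $N^{O(1)}(n+m)$. The total time is
$$2^{6CN}N^{O(1)}(n+m)=2^{O(k+|T|)}(n+m).$$
The advice strings are tried one at a time, so the space is polynomial. ∎

### Proof of Theorem 1

**Compression for DFVS.** Suppose we are given a feedback vertex set $W$ of size at most $k+1$ and want one of size at most $k$. Replace each vertex $v$ by an arc $v^-v^+$ and each arc $uv$ by $u^+v^-$.

A feedback vertex set $U$ of the original graph gives the feedback arc set $\{v^-v^+:v\in U\}$ of the new graph. Conversely, a feedback arc set of the new graph gives a feedback vertex set that is no larger: map every arc with head $v^-$ or $v^+$ to $v$.

The set $T=\{v^+:v\in W\}$ is a feedback vertex set of the new graph. Theorem 2 therefore solves the compression problem in time $2^{O(k)}(n+m)$.

**From compression to DFVS.** Iterative compression [10] adds the vertices one at a time. A solution for the first $i-1$ vertices, together with the $i$-th vertex, serves as $W$ for the first $i$ vertices. If some induced subgraph has no solution, neither does the whole graph. This already gives time $2^{O(k)}n(n+m)$ and polynomial space.

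To remove the factor $n$, we use a result of Lokshtanov, Ramanujan and Saurabh [7, Theorem 3.1], also restated in [11]: *if the compression problem can be solved in time $O(f(k)(n+m))$, then DFVS can be solved in time $k^{O(1)}f(k)(n+m)$.* This gives time $2^{O(k)}(n+m)$.

**DFAS.** Replace each vertex by $k+1$ copies. Replace each arc $uv$ by a new vertex that has arcs from all copies of $u$ and to all copies of $v$. The new graph has size $O((k+1)(n+m))$.

A feedback arc set of the original graph corresponds to a feedback vertex set of the new one. Conversely, a feedback vertex set of size at most $k$ spares some copy of every original vertex. So those of its vertices that represent arcs form a feedback arc set. Applying the DFVS algorithm finishes the proof. ∎
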